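# Smooth closed minimal submanifolds exist in every closed Riemannian manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a closed Riemannian manifold of dimension $N$, and let $3\le k<N$. We prove that $M$ contains infinitely many smooth closed immersed minimal submanifolds of dimension $k$. No assumption is made on the metric or the topology. The submanifolds can be chosen connected and equidistributed in the Grassmann bundle. If $2k<N$ and the metric is generic, they are embedded.

## 1. Introduction

Does every closed Riemannian manifold $M^N$ contain a smooth closed minimal submanifold of a given dimension $k$? Almgren [Alm] produced a stationary integral varifold for every $k$, but it may be singular. The best results on smooth solutions are the following.

- **Hypersurfaces, $N\le7$.** There is a smooth embedded one [Pit, SS], and in fact there are infinitely many [Son]. For generic metrics they equidistribute on average [MNS]. See [DH] for equidistribution in the Grassmann bundle.
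- **Hypersurfaces, $N\ge8$.** Min-max solutions may be singular [SS, Li]. They are smooth for generic metrics if $N=8$ [LW]. Minimizers in a nonzero homology class are smooth for generic metrics if $N\le11$ [CMSW].
- **Surfaces.** Variational methods give minimal surfaces in any codimension, in general with branch points [SU, PR]. See also [CZ].
- **Higher dimension and codimension.** Perturbing the metric need not remove singularities. Liu proved this for minimizers [Liu]. Carlotto, Li and Wang [CLW] proved it for isolated singularities, already when $(k,N)=(3,5)$.

To my knowledge, smooth existence in a general manifold was open for $3\le k\le N-2$ and for hypersurfaces with $N\ge9$, even for immersions and generic metrics. For arbitrary metrics it was also open for hypersurfaces with $N=8$. The results of [Liu, CLW] obstruct the approach through generic regularity. We construct smooth solutions directly.

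Let $G\to M$ be the bundle of unoriented tangent $k$-planes. A *diffuse varifold* is a measure $\mu$ on $G$ with smooth, strictly positive density. It is *stationary* if $\int\operatorname{div}_TY\,d\mu(T)=0$ for every vector field $Y$. The Liouville measure is an example, because the fibre average of $\operatorname{div}_TY$ is $\frac kN\operatorname{div}Y$.

**Theorem 1.1.** *Let $M^N$ be a closed connected smooth Riemannian manifold, let $3\le k<N$, and let $\mu$ be a stationary diffuse varifold of mass one. There are smooth minimal immersions $\Sigma_j\to M$ of closed connected $k$-manifolds such that*
$$\frac1{|\Sigma_j|}\int_{\Sigma_j}\Phi(T_z\Sigma_j)\,dA\longrightarrow\int_G\Phi\,d\mu\qquad\text{for all }\Phi\in C^0(G).$$

**Corollary 1.2.** *Let $3\le k<N$.*

1. *Every closed Riemannian $N$-manifold contains infinitely many geometrically distinct smooth closed immersed minimal $k$-submanifolds. Their tangent planes are dense in $G$.*
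2. *If $2k<N$, then for a generic metric in any conformal class the $\Sigma_j$ can be chosen embedded.*
3. *In the round sphere, every stationary $k$-varifold of mass one is a limit of normalized smooth closed connected minimal immersions.*

When $2k\ge N$ we obtain only immersions, so the existence of smooth *embedded* minimal hypersurfaces in high dimensions remains open. The proof does not cover $k=2$.

**Outline.** We fill $M$ with many overlapping small $k$-spheres, called *sheets*. Each sheet has nonzero mean curvature, but the mean curvature vectors through each point average to zero. We join the sheets by tiny copies of a complete minimal submanifold with $k+2$ planar ends, called a *junction*. Junctions act as springs, and their forces cancel the mean curvature of the sheets. The springs are so stiff that all sheets near a point move together with one ambient vector field. The linearized problem therefore reduces to an elliptic system on $M$.

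Several ideas come from elsewhere. Balancing mean curvature against many necks is the principle of doubling constructions [KY]. Junctions are made by attaching half-catenoids, as in [FP]. Assembling a closed object from equidistributed pieces is inspired by [KM]. The linear analysis uses the screening effect of [CM] and a form of velocity averaging [GLPS].

**Conventions.** We embed $M$ isometrically in a Euclidean space $\mathbb E$, so that vectors at different points can be compared. The symbol $\perp$ denotes the component normal to the plane under consideration. The first variation of area is $-\int\langle H,Y\rangle$. Constants implicit in $\lesssim$ and $O(\cdot)$, and small constants $c>0$, are independent of the gluing scale.

## 2. Junctions

Let $\Gamma$ be the decaying fundamental solution of $-\Delta$ on $\mathbb R^k$. A *junction* is a complete connected immersed minimal $k$-submanifold $\mathcal C$ of $\mathbb R^N$ which, outside a compact set, consists of $m$ graphs $\{s_i+y+\psi_i(y):y\in T_i,\ |y|>R\}$ with
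$$\psi_i(y)=q_i\Gamma(y)+O(|y|^{1-k}),\qquad q_i\in T_i^\perp. \tag{2.1}$$
All such expansions may be differentiated. Any minimal graph with $|\nabla^j\psi|\lesssim|y|^{-1/2-j}$ for $j\le2$ has an expansion (2.1), since $\Delta\psi=O(|\nabla\psi|^2|\nabla^2\psi|)$.

The integral of the outward conormal around the $i$-th end is $-q_i$. Hence the *flux* $q=(q_i)$ lies in
$$W(T)=\Big\{f\in\textstyle\bigoplus_iT_i^\perp:\ \sum_if_i=0\Big\}.$$
This is the orthogonal complement of the *translations* $(X^{\perp})_i$, $X\in\mathbb R^N$.

Let $\mathcal X$ and $\mathcal Y$ be the weighted $C^{2,1/2}$ and $C^{0,1/2}$ spaces of normal fields that are $O(|y|^{-1/2})$ and $O(|y|^{-5/2})$, respectively. Since $2-k<-\frac12<0$, the Jacobi operator $L:\mathcal X\to\mathcal Y$ is Fredholm of index zero [LM]. We call $\mathcal C$ *nondegenerate* if $L$ is invertible.

Suppose that it is. Given nearby affine planes, move the ends rigidly, interpolate on fixed annuli, and correct by a normal graph in $\mathcal X$. The implicit function theorem gives a smooth family of junctions $\mathcal C(s,T)$ with fluxes $q(s,T)$. Differentiating in $s$ in a direction $v\in\bigoplus T_i^\perp$ gives a Jacobi field whose expansion on the $i$-th end is
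$$J_v=v_i-(Bv)_i\Gamma+O(|y|^{1-k}),\qquad Bv=-\partial_vq. \tag{2.2}$$
The *stiffness* $B$ is symmetric by Green's formula, and it vanishes on translations.

We call a nondegenerate junction *elastic* if:

- the $T_i$ are distinct, and any $m-1$ of them intersect in $\{0\}$;
- $B\ge0$, and $\ker B$ consists exactly of the translations.

These conditions persist for nearby $(s,T)$.

**Proposition 2.1.** *For $3\le k<N$ there is an elastic junction with $m=k+2$ ends.*

*Proof.* It suffices to treat $N=k+1$. In each additional normal direction the Jacobi operator is the scalar Laplacian. It has no decaying kernel, and $\langle Bv,v\rangle=\int|\nabla J_v|^2$ vanishes only on constants.

*Step 1: the catenoid.* Let $K\subset\mathbb R^{k+1}$ be the catenoid with vertical axis, waist $S^{k-1}$ and unit normal $\nu$. Its ends have heights $\pm h_*$ and fluxes $\mp c_*e_{k+1}$, where $h_*,c_*>0$.

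Its decaying Jacobi fields are the horizontal translations. To see this, separate variables. In degree $0$ the solutions come from vertical translation and dilation, and no nonzero combination decays at both ends. In degree $1$ they come from horizontal translations and rotations, and the latter grow. In higher degrees, divide a decaying solution by the positive radial profile of a horizontal translation and apply the maximum principle.

For small $\theta\in\mathbb R^k$, let $K_\theta$ be $K$ with its upper end tilted by $\theta$, interpolated on a fixed annulus. Its mean curvature is $Z_\theta+O(|\theta|^2)$, where $Z_\theta$ is linear in $\theta$ and compactly supported. By the first variation formula, $\int Z_\theta\nu$ is a nonzero multiple of $\theta$. Thus the $Z_\theta$ pair nondegenerately with the horizontal translations.

*Step 2: gluing.* Let $b=(o_j,t_j)_{j=1}^k$ range over a small ball, with $o_j\in K$ near the point $e_j$ of the waist and $t_j$ near $1$. Put $K^0=K_{\theta_0}$. For small $\sigma>0$, let $K^j$ be a copy of $\sigma t_jK_{\theta_j}$ whose lower asymptotic plane is the tangent plane of $K$ at $o_j$, and whose axis points from $o_j$ along $\nu(o_j)$.

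Over an annulus $R\sigma\le|y|\le r_0$ in this tangent plane, take the graph of the sum of the two graph functions. Cut off the function of $K^0$ near the inner boundary and that of $K^j$ near the outer boundary. This forms a connected sum with $k+2$ ends.

Let $r$ be comparable to $\sigma+|x-o_j|$ on $K^j$ and its annulus, and to $1+|x|$ elsewhere. When all $\theta_j$ vanish, the mean curvature is supported in the annuli and is $O((\sigma/r)^{k-1})$.

For normal graphs $u$, mean curvatures $f$ and tilts, use the scale-invariant Hölder norms whose unit balls correspond to
$$|u|\le\sigma^{3/2}r^{-1/2},\quad|f|\le\sigma^{3/2}r^{-5/2},\quad|\theta_0|\le\sigma^{3/2},\quad|\theta_j|\le1\ \ (j\ge1).$$
The initial error has norm $O(\sigma^{1/2})$. The mean curvature map has uniformly bounded second derivatives near $(u,\theta)=0$, because $|u|/r\lesssim\|u\|$.

Restrict to those $u$ that are orthogonal to the functions $Z_\theta$ on each catenoid. The linearization in $(u,\theta)$ then has index zero. We claim that its inverse is uniformly bounded.

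Otherwise there is a sequence $\sigma\to0$ with unit vectors $(u,\theta)$ whose images tend to zero. Rescale on any one catenoid. The limit satisfies $Lu+Z_\theta=0$ and decays at infinity. The possible $O(r^{-1/2})$ singularities at the $o_j$ are removable. Pairing with horizontal translations gives $\theta=0$, and orthogonality then gives $u=0$.

By Schauder estimates the weighted supremum of $u$ stays bounded below, so it is nearly attained far along a neck or an end. Rescaling there gives a nonzero harmonic function on $\mathbb R^k\setminus\{0\}$ bounded by $C|y|^{-1/2}$. No such function exists, and the claim follows.

The contraction principle now gives junctions $\mathcal C_b$ with $\|(u,\theta)\|\lesssim\sigma^{1/2}$, at which the linearization is still onto. They depend smoothly on $b$. Indeed, we may parametrize the approximate solutions smoothly by one manifold so that their ends vary by similarities.

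*Step 3: some $\mathcal C_b$ is nondegenerate.* Give the lower and upper ends of $K^0$ the labels $0$ and $k+1$. Fluxes can be computed on fixed cycles of the rescaled catenoids. So, uniformly in $b$,
$$q_0\to c_*e_{k+1},\qquad q_{k+1}\to-c_*e_{k+1},\qquad\sigma^{1-k}q_j\to-c_*t_j^{k-1}\nu(o_j).$$
The Gauss map of $K$ is a local diffeomorphism. Fix $\sigma$ small. By Brouwer's theorem, the image of $b\mapsto(q_j/|q_0|)_{j=1}^k$ has nonempty interior. Moreover $q_0$ is vertical, $q_0,\dots,q_k$ is a basis, and
$$\textstyle\sum_iq_i\cdot s_i=-2c_*h_*+o(1)<0. \tag{2.3}$$

Now apply all similarities to the $\mathcal C_b$. Then $(q_0,\dots,q_k)$ fills an open set, and so do the directions $(T_0,\dots,T_{k+1})$. For fixed directions, write the asymptotic planes as $\{q_i\cdot x=c_i\}$ with the $q_i$ held fixed. Translations change $(c_i)$ by any vector of sum zero. Dilations multiply $\sum c_i\ne0$ by any positive number. Hence the configurations of asymptotic planes fill an open set.

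By Sard's theorem, the map from $b$ and the similarity to this configuration is a submersion somewhere. At the corresponding junction, every infinitesimal tilt of the ends agrees with a Jacobi field up to an element of $\mathcal X$. By Step 2, $L$ maps $\mathcal X\oplus\{\text{tilts}\}$ onto $\mathcal Y$. Therefore $L\mathcal X=\mathcal Y$, and $L$ is invertible because its index is zero.

*Step 4: stiffness.* Any $k+1$ of the $q_i$ are independent, which gives the condition on the $T_i$. The translations have codimension one in $\bigoplus T_i^\perp$. For the dilation $v=(s_i^\perp)$ we have $Bv=-(k-1)q$, so $\langle Bv,v\rangle>0$ by (2.3). ∎

## 3. A balanced continuum of spheres

### 3.1 Second variation

For $T\in G$ with orthonormal basis $e_i$, put
$$\mathfrak q_T(X,Y)=\langle(\nabla_iX)^\perp,\nabla_iY\rangle+\operatorname{div}_TX\operatorname{div}_TY-\langle\nabla_iX,e_j\rangle\langle\nabla_jY,e_i\rangle-\langle \mathrm{Rm}(X,e_i)e_i,Y\rangle .$$
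For a stationary diffuse $\mu$, the form $Q_\mu=\int\mathfrak q\,d\mu$ is the Hessian of mass under diffeomorphisms. Write $Q_\mu(X,Y)=-\int_M\langle\mathcal AX,Y\rangle$.

The operator $\mathcal A$ is self-adjoint. It is elliptic because the symbol of $Q_\mu$ is $\int|\xi^\top|^2|X^\perp|^2d\mu_x>0$. Its kernel contains the space $\mathfrak k$ of Killing fields. We call $\mu$ *nondegenerate* if $\ker\mathcal A=\mathfrak k$.

**Lemma 3.1.** *Nondegenerate varifolds are $C^\infty$-dense among stationary diffuse varifolds.*

*Proof.* Let $\mathcal V$ be the space of smooth signed densities on $G$ that are orthogonal, on each fibre, to all functions $T\mapsto\operatorname{tr}_Tb'$ with $b'$ a symmetric form. Adding an element of $\mathcal V$ preserves stationarity.

Among all such perturbations in a small neighbourhood, choose $\mu$ of least nullity. Then $Q_{\mu'}$ vanishes on $\ker Q_\mu$ for every $\mu'\in\mathcal V$. Otherwise $\mu+t\mu'$ would have smaller nullity for small $t\ne0$.

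Let $X\in\ker Q_\mu$, and let $b$ be the symmetric part of $\nabla X$. We have
$$\mathfrak q_T(X,X)=(\operatorname{tr}_Tb)^2-2\big|b|_T\big|^2+\operatorname{tr}_Tb'$$
for a symmetric form $b'$. Hence $(\operatorname{tr}_Tb)^2-2|b|_T|^2$ is itself of the form $\operatorname{tr}_Tb''$.

Take an eigenbasis $e_i$ of $b$ with eigenvalues $b_i$. Let $T$ be spanned by $e_1\cos t+e_2\sin t$ and $k-1$ other basis vectors. The coefficient of $\cos4t$ in this function is $-(b_1-b_2)^2/8$, and it must vanish. Thus $b=fg$ for a function $f$, where $g$ is the metric.

Differentiate mass first along $X$ and then along $Y$, and use stationarity for $fY$:
$$0=Q_\mu(X,Y)=k\int(Y\cdot\nabla f+f\operatorname{div}_TY)\,d\mu=k\int Y\cdot(\nabla f)^\perp d\mu.$$
Taking $Y=\nabla f$ shows that $f$ is constant. Since $\int\operatorname{div}X=0$, we get $f=0$. ∎

### 3.2 Sheets

A *sheet system* consists of a closed connected manifold $P$ with a smooth positive probability measure $da$, and a smooth map $\iota:\Omega=P\times S^k\to M$. We require each $\iota(a,\cdot)$ to be an embedding, whose image $S_a$ is a *sheet*. We also require the tangent plane map $T:\Omega\to G$ to be a surjective submersion.

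Put $d\omega=da\,dA_{S_a}$. The varifold of the system is the diffuse varifold $T_\#d\omega$.

**Lemma 3.2.** *After normalizing mass, every stationary diffuse varifold is a limit of stationary nondegenerate varifolds of sheet systems.*

*Proof.* We may assume that $\mu$ is nondegenerate. Let $P$ be a component of the bundle of orthonormal frames $I:\mathbb R^N\to T_xM$, weighted by the density of $\mu$ at $I(\mathbb R^k)$. Identify $S^k$ with the ellipsoid $\{|y|^2+t^2/\epsilon^2=1\}\subset\mathbb R^k\times\mathbb R$, and put $\iota(I,z)=\exp_x(\rho Iz)$.

As $\rho\to0$, the tangent plane map converges smoothly to the submersion $(I,z)\mapsto I(T_zS^k)$. As $\epsilon\to0$, the tangent planes of the ellipsoid converge in measure to $\mathbb R^k$. So we obtain sheet systems whose normalized varifolds $\mu'$ converge smoothly to $\mu$.

Let $\mathcal E_{\mu'}(X)$ be the $L^2$ gradient of the mass of $(\exp X)_\#\mu'$. It vanishes at $(\mu,0)$, where its derivative in $X$ is $-\mathcal A$. The implicit function theorem gives a small $X\perp\mathfrak k$ with $\mathcal E_{\mu'}(X)=Z\in\mathfrak k$. This $X$ is smooth by elliptic regularity.

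Composing $\exp X$ with the flow of $Z$ preserves mass and varies $X$ in the direction $Z+o(\|Z\|)$. Hence $Z=0$. The system $(\exp X)\circ\iota$ is therefore stationary. It is nondegenerate because nullity is upper semicontinuous. ∎

It suffices to prove Theorem 1.1 for such varifolds. **From now on we fix a sheet system whose varifold $\mu$ is stationary and nondegenerate.** We do not normalize its mass.

Disintegrate $d\omega=d\omega_x\,dx$ over the fibres $\Omega_x=\iota^{-1}(x)$. Let $H_S:\Omega\to\mathbb E$ be the mean curvature vector of the sheets. Stationarity says that
$$\int_{\Omega_x}H_S\,d\omega_x=0\quad\text{for every }x. \tag{3.1}$$
Define a positive definite endomorphism of $T_xM$ by $\Theta X=\int_{\Omega_x}X^\perp d\omega_x$.

### 3.3 Sites

Fix an elastic junction with planes $s_i^0+T_i^0$. The derivative $\partial_sq=-B$ maps onto $W(T^0)$. So there are finitely many $s^l$ near $s^0$ such that the fluxes $q(s^l,T)$ form a basis of $W(T)$ when $T=T^0$. The same then holds on a product $U_1\times\dots\times U_m$ of small neighbourhoods with disjoint closures.

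Choose finitely many local orthonormal frames $I_x$, each with a cutoff $\chi\ge0$, and nonzero cutoffs $0\le\chi_i\in C_c^\infty(U_i)$. We arrange that the sets $\{\chi(x)\chi_1(I_x^{-1}T)>0\}$ cover $G$.

A *type* $t$ consists of one of these frames, an index $l$ and a sign. A *site* of type $t$ is a tuple $(x,\omega_1,\dots,\omega_m)$ with $\omega_i\in\Omega_x$ and $I_x^{-1}T(\omega_i)\in U_i$. It carries the junction
$$\pm I_x\,\mathcal C\big(s^l,(I_x^{-1}T(\omega_i))_i\big)\subset T_xM.$$
The asymptotic planes of this junction are $s_{t,i}(x)+T(\omega_i)$, where $s_{t,i}(x)=\pm I_xs_i^l$. Changing the sign reverses the flux. We extend the stiffness $B$ by zero to $\mathbb E^m$.

Let $\Lambda$ be the space of sites of all types, with the measure
$$\lambda_0=\chi(x)\,dx\prod_i\chi_i(I_x^{-1}T(\omega_i))\,d\omega_x(\omega_i).$$
If $\lambda$ is $\lambda_0$ times a smooth positive function, define an operator $\mathcal B$ on functions $\Omega\to\mathbb E$ by
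$$\int_\Omega\langle\mathcal Bu,\varphi\rangle\,d\omega=\int_\Lambda\big\langle B(u(\omega_i))_i,(\varphi(\omega_i))_i\big\rangle\,d\lambda. \tag{3.2}$$
It acts on each fibre $\Omega_x$ separately. The diagonal and off-diagonal blocks of $B$ give $\mathcal B=D+E$, where $D$ is a smooth multiplication operator and $E$ has a smooth kernel on each fibre.

**Lemma 3.3.** *The matrix $D(\omega)$ is positive definite on $T(\omega)^\perp$. On normal fields over $\Omega_x$ we have $\mathcal B\ge0$, with kernel $\{X^\perp:X\in T_xM\}$. Moreover, $\lambda$ can be chosen so that*
$$\int_\Lambda\sum_i\langle q_i,\varphi(\omega_i)\rangle\,d\lambda=-\int_\Omega\langle H_S,\varphi\rangle\,d\omega\quad\text{for all }\varphi. \tag{3.3}$$

*Proof.* A nonzero tuple supported on one end is not a translation. This gives the claim about $D$.

If $\mathcal Bu=0$, then $u=-D^{-1}Eu$ is smooth. For each type, the density of $\lambda$ is positive on a product of open subsets of $\Omega_x$. At each point of this product there is an $X$ with $u(\omega_i)=X^\perp$ for all $i$. Any $m-1$ entries determine $X$. Changing one entry at a time shows that $X$ is constant on the product. If the first factors of two such products overlap, their constants agree. The first factors are the preimages of an open cover of the connected space $G_x$. So $u=X^\perp$ for a single $X$.

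Take $\lambda=\lambda_0$ for the moment. The operators $\mathcal B$ form a smooth self-adjoint Fredholm family with kernels of constant dimension. By (3.1), there is a smooth $u$ with $\mathcal Bu=-H_S$.

For each frame, sum $B(u(\omega_i))_i$ over $l$ and the sign. The sum lies in $W(T)$, so it equals $\sum_lc_lq^l$ with smooth coefficients $c_l$, where $q^l$ is the flux of type $(l,+)$. Put $\lambda=(C\pm c_l/2)\lambda_0$ on type $(l,\pm)$, with $C$ large. This gives (3.3). ∎

We fix this $\lambda$ and the corresponding $\mathcal B=D+E$.

## 4. Choosing finitely many sheets and sites

Let $\tau\to0$ be the size of the junctions, and write $\lg=\log(1/\tau)$. We use the following scales, in increasing order.

| Scale | Role |
|---|---|
| $\varrho=\tau^{1-1/(100k)}$ | radius on which the surface is close to one junction |
| $d_0=\tau^{1/(20k)}d$ | least distance between junctions on a sheet |
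| $d=\tau^{1-1/k}$ | mean distance between junctions on a sheet |
| $\ell_0=\tau^{5/8}$ | size of the sampling cells |
| $\ell=\tau^{3/5}$ | radius at which ends are cut off |
| $h=\tau^{1/2}$ | screening length |

Partition $P$ into $n$ sets $P_j$ of measure $1/n$ and diameter at most $\tau^2$, with $n\lesssim\tau^{-2\dim P}$. Such partitions exist by [GL]. Pick $a_j\in P_j$. We will use the sheets $S_{a_j}$.

Partition $S^k$ into sets of diameter $\lesssim\ell_0$ and volume $\gtrsim\ell_0^k$. Their products with the $P_j$ are the *cells* of $\Omega$. Let $\Pi$ denote averaging over cells.

Extend each $s_{t,i}$ from a neighbourhood of $\operatorname{spt}\chi$ to a vector field on $M$, and lift it to $\Omega$. Let $\Psi_{t,i}$ be the time-$\tau$ flow of the lift. It maps fibres to fibres. A site $e$ determines $m$ *marks*: if $\Psi_{t,i}\omega_i=(a,z)$ with $a\in P_j$, the $i$-th mark is $z_{e,i}=(a_j,z)$. Then
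$$\iota(z_{e,i})=\exp_x(\tau s_{t,i}(x))+O(\tau^2),\qquad T(z_{e,i})=T(\omega_i)+O(\tau). \tag{4.1}$$
The marks of one site lie on distinct sheets, since they are close in $M$ while their tangent planes are not.

For a finite set of sites, define a cellwise constant function $\mathbf q$ and an operator $\mathcal K$ by
$$\langle\mathbf q,\varphi\rangle_{L^2}=\frac{\tau^{k-1}}n\sum_{e,i}\langle q_{e,i},\Pi\varphi(z_{e,i})\rangle,$$
$$\langle\mathcal Ku,\varphi\rangle_{L^2}=\frac{\tau^{k-1}}n\sum_e\big\langle B_e(\Pi u(z_{e,i}))_i,(\Pi\varphi(z_{e,i}))_i\big\rangle .$$
Let $\mathcal B^\tau=D^\tau+E^\tau$ be defined by (3.2), with $u$ and $\varphi$ evaluated at $\Psi_{t,i}\omega_i$. Note that $D^\tau=D+O(\tau)$.

**Lemma 4.1.** *For small $\tau$ there is a finite set of sites with the following properties.*

- **(S1)** *Marks on the same sheet are $d_0$-separated. A ball of radius $\rho\ge\ell_0$ in a sheet contains $\lesssim(\rho/d)^k$ marks.*
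- **(S2)** $|\mathbf q+H_S|\lesssim\tau^c$.
- **(S3)** $\|\mathcal K-\Pi\mathcal B^\tau\Pi\|_{L^p\to L^p}\to0$ *for each* $2\le p<\infty$.

*Proof.* Draw $\lfloor n\tau^{1-k}\lambda(\Lambda)\rfloor$ independent sites with law $\lambda/\lambda(\Lambda)$. A cell receives $O(n_0)$ marks in expectation, where $n_0=(\ell_0/d)^k\ge\tau^{-1/8}$. Up to errors $O(\tau)$, the expectations of $\mathbf q$ and $\mathcal K$ are $-\Pi H_S$, by (3.3), and $\Pi\mathcal B^\tau\Pi$.

We use the matrix Bernstein inequality [Tro, Theorem 1.4]. For independent centred symmetric $J\times J$ matrices $A_e$ with $\|A_e\|\le b$ and $\|\sum\mathbf EA_e^2\|\le s$, it gives
$$\mathbf P\big(\|\textstyle\sum A_e\|\ge t\big)\le2J\exp\big(-t^2/(2s+2bt/3)\big).$$
The summands of $\mathcal K$ are nonnegative and have $L^2$ norm $\lesssim1/n_0$. Their expected sum is bounded. So we may take $b,s\lesssim1/n_0$, with $J$ polynomial in $1/\tau$.

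Take $t=n_0^{-1/4}$, and apply the scalar case to the count and the force in each cell. With probability tending to one, every cell has $\lesssim n_0$ marks, (S2) holds, and $\|\mathcal K-\Pi\mathcal B^\tau\Pi\|_{L^2\to L^2}\lesssim\tau^c$. Both operators are then bounded on $L^\infty$, so interpolation gives (S3).

It remains to separate the marks. Say that two sites *conflict* if they have marks on one sheet within distance $d_0$. Given one site, the expected number of its conflicts is $\lesssim(d_0/d)^k=\tau^{1/20}$. With probability tending to one, no site has more than $\lg$ conflicts.

Fix a cell. The expected number of conflicting ordered pairs whose first member has a mark in the cell is some $s'\lesssim n_0\tau^{1/20}$. By independence, $j$ disjoint such pairs exist with probability at most $(s')^j/j!$, as in [ET]. Take $j=\lceil n_0\tau^{1/40}\rceil$ and sum over cells.

Every conflicting site with a mark in the cell belongs to a maximal disjoint family of these pairs, or conflicts with a member of that family. Hence, with probability tending to one, each cell meets $\lesssim n_0\tau^{1/40}\lg$ conflicting sites.

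Delete all conflicting sites. This changes $\mathbf q$ by $O(\tau^{1/40}\lg)$, and changes $\mathcal K$ by the same amount on $L^1$ and $L^\infty$. ∎

## 5. The approximate solution

The junctions in use form a compact family. Fix $R$ so large that their ends are graphs of small slope over $|y|\ge R/2$. Around each mark, use normal coordinates $y$ on the sheet and a radially parallel normal frame. By (4.1), these can be matched with the corresponding end.

Let $\chi$ now denote a cutoff equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. To the mark $z_{e,i}$ associate the normal field
$$\chi(|y|/\ell)\,\tau\psi_{e,i}(y/\tau),\qquad|y|\ge R\tau.$$
Multiply it by a cutoff that vanishes within $2R\tau$ of every other mark and equals $1$ beyond distance $3R\tau$ from those marks. Let $U$ be the sum of these fields on the sheet. Their supports overlap.

Take the normal graph of $U$ over each sheet with the $R\tau$-discs about the marks removed. For each site, insert the compact core of $\exp_x(\tau\mathcal C_e)$. On $R\tau\le|y|\le2R\tau$ the two surfaces differ by $O(\tau^2)$, with derivatives scaled by $\tau$, and we interpolate between them.

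The result is a closed immersed submanifold $\Sigma$. Denote its second fundamental form by $A$ and its mean curvature by $H_0$, and put $d\mathfrak m=n^{-1}dA_\Sigma$.

### 5.1 Weights

Let $|z-o|$ denote distance within a sheet, and let $o$ run over the marks of that sheet. Define
$$r=\max\{\tau,\min\{d_0,\min_o|z-o|\}\},\qquad\gamma=h+(\tau/r)^{k-1},$$
$$w=1+\sum_{|z-o|\le2\ell}\frac{\tau^{k-1}}{(\tau+|z-o|)^k}.$$
On the cores put $r=\tau$, $\gamma=1$ and $w=1/\tau$.

Let $\sum'$ denote the sum over marks within $2\ell$ of $z$, omitting the nearest. Separation gives
$$\sum{}'\,\tau^{k-1}|z-o|^{j-k}\lesssim\tau^{-1/20}\ell^j\ \ (j=1,2),\qquad\sum{}'\,\tau^{k-1}|z-o|^{-k}\lesssim\tau^{-1/20}\lg. \tag{5.1}$$
It follows that $rw\lesssim\gamma\lesssim1$ and $r^2w\lesssim\tau$, and that
$$|U|\lesssim\tau,\qquad|\nabla U|\lesssim\gamma,\qquad|\nabla^{2+j}U|+|\nabla^jA|\lesssim wr^{-j}. \tag{5.2}$$

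Let $\Sigma_e$ be the core of $e$ together with its $m$ annuli out to radius $\varrho$. By (5.1), the other marks contribute $O(\tau^{23/20})$ to $U$ there. With the corresponding derivative bounds, this gives:
$$\tau^{-1}\Sigma_e\text{ is }O(\tau^{1/10})\text{-close in }C^4\text{ to the part }|y|\le\varrho/\tau\text{ of }\mathcal C_e. \tag{5.3}$$

By (S1), the averages of $w$ and $\gamma$ over any $\ell$-ball of a sheet are $\lesssim\lg$ and $\lesssim h$, respectively. Hence, for balls $B_\rho\subset M$ with $\rho\ge h$,
$$\mathfrak m(B_\rho)\lesssim\rho^N,\qquad\int_{B_\rho}w\,d\mathfrak m\lesssim\rho^N\lg,\qquad\int_{B_\rho}\gamma\,d\mathfrak m\lesssim\rho^Nh. \tag{5.4}$$
Passing from the sheets to $\Sigma$ moves points by $O(\tau)$, and changes tangent planes and area elements by $O(\gamma)$. So if $\Phi$ is a function on $G$ supported over $B_\rho$, then
$$\Big|\int_\Sigma\Phi\,d\mathfrak m-\int_G\Phi\,d\mu\Big|\lesssim\rho^N\sup\big(h|\Phi|+h|\nabla_T\Phi|+\tau|\nabla_x\Phi|\big). \tag{5.5}$$
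Here $\nabla_T$ and $\nabla_x$ are the vertical and horizontal derivatives on $G$.

Let $[f](z)$ be the scale-invariant $C^{0,1/2}$ norm of $f$ on the intrinsic ball of radius $cr(z)$. On such a ball the weights vary by bounded factors, and the rescaled geometry is bounded. Put
$$\|f\|=\sup\,[f]/w,\qquad\|V\|_*=\sup(|V|+|\nabla V|)+\|\nabla^2V\|.$$

**Lemma 5.1.** *There is $c_0\in(0,1)$ such that $\|H_0\|\lesssim\tau^{c_0}$.*

*Proof.* On $\Sigma_e$ we have $|H_0|\lesssim\tau^{-9/10}$ by (5.3), while $w\gtrsim\tau^{-99/100}$.

Elsewhere $r\ge\varrho$ and $H_0=H_S+\Delta^\perp U+O(\gamma w)$. Away from $y=0$ we have $\Delta(\chi(|y|/\ell)\Gamma)=\ell^{-k}\beta(y/\ell)$, where $\beta$ is smooth, radial, compactly supported and has integral $1$. By (2.1),
$$\Delta^\perp U=\sum_o\tau^{k-1}q_o\,\ell^{-k}\beta(|z-o|/\ell)+O(\tau^cw).$$
By (S1), replacing the sum by an integral against $\mathbf q$ costs $O(\ell_0/\ell)$. By (S2), that integral is $-H_S+O(\tau^c)$.

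Thus $|H_0|\lesssim\tau^cw$ everywhere. Interpolating with $|\nabla H_0|\lesssim w/r$ gives the Hölder bound. ∎

### 5.2 The mean curvature operator

Let $V$ be any vector field along $\Sigma$, not necessarily normal. Transport the mean curvature vector of $\exp V$ back to $\Sigma$, and let $\mathcal H(V)$ be its normal component. Then $\mathcal H(V)=H_0+\mathcal LV+\mathcal N(V)$, where
$$\mathcal LV=(\Delta_\Sigma V)^\perp-2A(e_i,e_j)\langle\nabla_iV,e_j\rangle+(\mathrm{Rm}(V,e_i)e_i)^\perp. \tag{5.6}$$
On normal fields $\mathcal L$ is the Jacobi operator $L$.

The expression $\mathcal H(V)$ is affine in $(A,\nabla^2V)$. Its coefficients are smooth functions of the point, the tangent plane, $V$ and $\nabla V$. By (5.2), for small $\|V\|_*$ and $\|V'\|_*$,
$$\|\mathcal N(V)-\mathcal N(V')\|\lesssim(\|V\|_*+\|V'\|_*)\|V-V'\|_*. \tag{5.7}$$

For a vector field $Y$ on $M$ we also have the second variation identity
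$$\int\langle\mathcal LV,Y\rangle\,d\mathfrak m=-\int\mathfrak q(V,Y)\,d\mathfrak m+O\Big(\int|H_0||\nabla V||Y|\,d\mathfrak m\Big). \tag{5.8}$$
To obtain it, integrate $\langle\Delta_\Sigma V,Y^\perp\rangle$ by parts and apply the divergence theorem to $(\operatorname{div}_\Sigma V)Y^\top-(\nabla_{Y^\top}V)^\top$.

## 6. Reduction to an equation on the sheets

Fix $2\le p<\infty$. For functions on $(\Omega,d\omega)$ or $(\Sigma,d\mathfrak m)$, put
$$\|\varphi\|_{p,x}^p=h^{-N}\int_{\text{points over }B_h(x)}|\varphi|^p,\qquad\|\varphi\|_p=\sup_x\|\varphi\|_{p,x}.$$
On $\Omega$, the operators $\nabla$ and $\Delta$ act along the sheets and componentwise in $\mathbb E$. Let $\mathcal M$ be radial mollification along the sheets at radius $\ell$.

Let $u$ be a normal field on $\Sigma$. Away from the cores, let $\hat u$ be the normal field on the sheet whose projection to the normal space of $\Sigma$ is $u$. Let $\zeta$ be a cutoff that vanishes within $3R\tau$ of the marks and equals $1$ beyond $4R\tau$. The *sheet average* of $u$ is
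$$v=\mathcal M(\zeta\hat u),$$
extended to $\Omega$ by $v(a,z)=v(a_j,z)$ for $a\in P_j$.

**Lemma 6.1.** *Suppose that $|u|\le1$ and $\tau\|Lu\|\le1$.*

*(a) We have $\tau|\nabla u|\lesssim\gamma\lg$ and $\tau\|\nabla^2u\|\lesssim\lg^2$. Also $|v|+h|\nabla v|\lesssim\lg$, and $v$ is normal up to $O(\ell)$.*

*(b) Suppose also that $\tau Lu=F(T_z\Sigma)+O(\tau^\delta w)$, where $\delta>0$ and $F:G\to\mathbb E$ satisfies $|F|+|\nabla_TF|+h|\nabla_xF|\le1$. Then there is $c=c(k,\delta)>0$, independent of $p$, such that*
$$\tau\Delta v=F+\mathcal M\mathcal Kv+O(\tau^c),\qquad\|v\|_p\lesssim\|u\|_p\lesssim\|v\|_p+\tau^c.$$

*Proof.* (a) Since $r^2w\lesssim\tau$, local Schauder estimates give $r|\nabla u|+r^2[\nabla^2u]\lesssim1$. This proves the bounds on $u$ where $r\lesssim\tau$.

Away from the cores, the metrics of $\Sigma$ and of the sheet differ by $O(\tau+\gamma^2)$. By (5.2), the first-order and zeroth-order coefficients of $L$, written in terms of $\hat u$, are $O(w)$ and $O(w/r)$. Since $(\tau+\gamma^2)/r\lesssim w$ and $\gamma\lesssim\tau/r$, we get
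$$[\Delta\hat u-Lu]\lesssim w/r. \tag{6.1}$$
Hence $[\Delta(\zeta\hat u)]\lesssim w/\tau$ on the whole sheet. Green's representation on the $h$-ball about $z$ gives
$$\tau|\nabla(\zeta\hat u)|(z)\lesssim h+\int_{|z'-z|\le h}\frac{w(z')\,dz'}{|z-z'|^{k-1}},$$
$$\tau[\nabla^2(\zeta\hat u)](z)\lesssim w(z)+\int_{cr\le|z'-z|\le h}\frac{w(z')\,dz'}{|z-z'|^{k}}.$$
A mark $o$ contributes $\lesssim\lg\cdot\tau^{k-1}(\tau+|z-o|)^{1-k}$ to the first integral and $\lesssim\lg\cdot\tau^{k-1}(\tau+|z-o|)^{-k}$ to the second. Sum these using (5.1) within distance $2\ell$ and (S1) beyond it. This proves the bounds on $u$.

The bound on $\nabla v$ follows because $\gamma$ has $\ell$-averages $\lesssim h$. Normal spaces vary by $O(\ell)$ on an $\ell$-ball, which gives the last assertion.

(b) *Step 1: away from the junctions.* The potential estimate for the deviation of a function from its mean, together with (a) and (5.1), gives
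$$|u-v|\lesssim\lg\cdot\big(\ell/h+(\tau/r)^{k-2}+\tau^{3/20}\big)\lesssim\tau^c\qquad\text{where }r\ge\varrho. \tag{6.2}$$

*Step 2: on a junction.* On the part $|y|\le R'$ of a junction in our family, uniformly for large $R'$,
$$\sup|\phi|\lesssim\sup_{|y|=R'}|\phi|+\sup(1+|y|)^{5/2}|L\phi|. \tag{6.3}$$
Suppose not. Then there is a sequence with $R'\to\infty$ and $\sup|\phi|=1$ along which the right side tends to zero. On the ends $\Delta|\phi|\ge-C|y|^{-5/2}$. The barrier $|y|^{-1/2}$ therefore gives $|\phi|\le o(1)+C|y|^{-1/2}$. A subsequence converges to a nonzero Jacobi field in $\mathcal X$, contradicting nondegeneracy.

Use (5.3) to regard $u|_{\Sigma_e}$ as a field on $\mathcal C_e$. Put $\mathbf v=(v(z_{e,i})^\perp)_i$, $\phi=u-J_{\mathbf v}$ and $R'=\varrho/\tau$. The boundary values of $\phi$ are $O(\tau^c)$ by (6.2) and (a). Also $|L\phi|\lesssim\tau^{1/10}+\tau^\delta(1+|y|)^{-k}$. By (6.3) and interior estimates, there is $c'>0$ with
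$$|u-J_{\mathbf v}|\lesssim\tau^{c'}\ \text{ on }\Sigma_e, \tag{6.4}$$
and the same bound holds for the rescaled gradient on $|y|\le R'/2$.

Put $R''=\tau^{-c''}$, where $c''=\min\{c',1/100\}/(2k)$. Compute the flux of $\hat u$ through $|y|=R''$ using (2.2) and (6.4):
$$\int_{|z-z_{e,i}|\le\tau R''}\tau\Delta(\zeta\hat u)=\tau^{k-1}\big((B_e\mathbf v)_i+O(\tau^c)\big). \tag{6.5}$$

*Step 3: averaging.* Outside these discs, (6.1) gives $\tau\Delta\hat u=F+O(\tau^cw)$. The discs occupy a fraction $O(\tau^c)$ of each $\ell$-ball. Inside each disc, $\tau\Delta(\zeta\hat u)$ has total variation $\lesssim\tau^{k-1}\lg$.

After applying $\mathcal M$, we may therefore spread the mass (6.5) uniformly over the cell of the mark, at cost $O(\lg\cdot\ell_0/\ell)$. Replacing $v$ by $\Pi v$ costs $O(\lg\cdot\ell_0/h)$. Thus
$$\mathcal M\big(\tau\Delta(\zeta\hat u)\big)=F+\mathcal M\mathcal Kv+O(\tau^c).$$
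The commutator $[\Delta,\mathcal M]$ has kernel $O(\ell^{-k-1})$, so it contributes $O(\tau/\ell)$. Passing from $S_{a_j}$ to $S_a$ with $a\in P_j$ costs $O(\tau^c)$. This proves the equation.

The bound $\|v\|_p\lesssim\|u\|_p$ is Jensen's inequality. For the converse, use (6.2) outside the $\Sigma_e$. On $\Sigma_e$, which has volume $\lesssim\varrho^k$, (6.4) gives $|u|\lesssim\sum_i|v(z_{e,i})|+\tau^c$. The $\varrho$-discs about the marks are disjoint, and $v$ is constant on each up to $O(\tau^c)$. Summing gives the claim. ∎

## 7. Blow-up at the screening length

Consider a sequence $\tau\to0$ and points $x_\tau\to x$. Use normal coordinates at $x_\tau$, dilated by $1/h$, and a local trivialization of $\iota$. Functions on $\Omega$ become functions of $(y,\omega)\in\mathbb R^N\times\Omega_x$ on growing domains.

The measures $h^{-N}d\omega$ converge to $dy\,d\omega_x$. The sheets converge smoothly to the planes $(y+T(\omega))\times\{\omega\}$. Let $\Delta_T$ be the Laplacian in $y$ along $T(\omega)$.

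**Lemma 7.1.** *Let $v=v_\tau:\Omega\to\mathbb E$ be independent of $a$ on each $P_j$, and normal up to a uniform $o(1)$. Suppose that*
$$\|v\|_p\lesssim1,\qquad|v|+h|\nabla v|\lesssim\tau^{-1/100},\qquad\tau\Delta v=F+\mathcal M\mathcal Kv+o(1)$$
*uniformly, where $F$ is bounded and converges locally uniformly to $F_\infty$ after blow-up. If $v$ converges weakly to $v_\infty$, then*
$$\Delta_Tv_\infty=F_\infty+\mathcal Bv_\infty .$$
*If $v_\infty=0$, then $\|v\|_{p,x_\tau}\to0$.*

*Proof.* The operators in (S3) move supports in $M$ by $O(\ell_0)$. So (S3) also holds for the norm $\|\cdot\|_p$. Since $\ell|\nabla v|\to0$, we obtain
$$-\tau\Delta v+Dv=-F-\mathcal M\Pi E^\tau v+o(1)\quad\text{in }\|\cdot\|_p. \tag{7.1}$$
Testing against smooth functions gives the limit equation.

Now let $v_\infty=0$, so that $F_\infty=0$. We claim that for every smooth function $\phi$ on $\Omega_x$, the fibre integrals
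$$(\mathcal Iv)(y)=\int\phi(\omega)\,v(y,\omega)\,d\omega_y$$
tend to zero strongly in $L^p_{\rm loc}(\mathbb R^N)$.

By (7.1) and interior estimates on each sheet, $\|h\nabla v\|_p\lesssim1$. Let $\mathcal M_\epsilon$ be symmetric mollification along the sheets at radius $\epsilon h$. Then $\|v-\mathcal M_\epsilon v\|_p\lesssim\epsilon$. It therefore suffices to show that $\mathcal Tv\to0$ in $L^p$, where $\mathcal T=\eta\,\mathcal I\mathcal M_\epsilon$, for fixed $\epsilon$ and a fixed cutoff $\eta(y)$.

The kernel of $\mathcal T\mathcal T^*$ at $y$ is the push-forward of a density on $\{(\omega,\xi):\xi\in T(\omega),\ |\xi|\le2\epsilon\}$ under the rescaled exponential maps of the sheets. The densities converge uniformly. The maps converge in $C^1$ to $(\omega,\xi)\mapsto y+\xi$. This limit is a submersion wherever $\xi\ne0$, because $T:\Omega_x\to G_x$ is a submersion.

Hence the kernels converge in $L^1$, uniformly in $y$, to $\eta(y)\mathsf k(y-y')\eta(y')$ with $\mathsf k\in L^1$. By symmetry and the Schur test, $\mathcal T\mathcal T^*$ converges in norm to a compact operator on $L^2$.

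Let $S_t$ be mollification on $\mathbb R^N$ at radius $t$. It follows that
$$\lim_{t\to0}\limsup_{\tau\to0}\|(1-S_t)\mathcal T\|_{L^2\to L^2}=0.$$
These operators are bounded on $L^\infty$, so the same holds on $L^p$. For fixed $t$, weak convergence gives $S_t\mathcal Tv\to0$ in $L^p$. This proves the claim.

The function $E^\tau v$ is a finite sum of fibre integrals of $v$ against convergent smooth kernels. Each is evaluated at the image of $y$ under a diffeomorphism tending to the identity. Approximating the kernels by finite sums of products, the claim gives $E^\tau v\to0$ in $L^p_{\rm loc}$.

So the right side of (7.1) is bounded in $\|\cdot\|_p$ and tends to zero in $L^p_{\rm loc}$. Multiply (7.1) by $e^{-\epsilon'\operatorname{dist}(x_\tau,\cdot)/h}|v|^{p-2}v$ and integrate over $\Omega$. Since $D$ is positive definite on normal vectors, the term containing the derivative of the weight can be absorbed when $\epsilon'$ is small. We conclude that $\|v\|_{p,x_\tau}\to0$. ∎

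**Lemma 7.2.** *Let $u$ be a normal field on $\mathbb R^N\times\Omega_x$ with $\Delta_Tu=\mathcal Bu$. Suppose that its $L^2$ norm over $B_1(y)\times\Omega_x$ is $O(1+|y|^{1+\alpha})$ for some $\alpha<1$. Then $u=Y(y)^\perp$ for an affine vector field $Y$.*

*Proof.* Regard $u$ as a tempered distribution with values in the normal fields in $L^2(\Omega_x)$. Its Fourier transform is annihilated by $|\xi^\top|^2+\mathcal B$.

For $\xi\ne0$ this operator is injective, since $\mathcal B\ge0$ and $\xi^\top\ne0$ almost everywhere. It is a compact perturbation of the invertible operator $|\xi^\top|^2+D$, so it is invertible. Thus the Fourier transform is supported at $0$, and $u$ is a polynomial in $y$.

By the growth bound, $u$ is affine in $y$. Then $\mathcal Bu=0$, and Lemma 3.3 applies. ∎

## 8. The linear estimate

We solve the linearized equation with $V=X+u$, where $X$ is a vector field on $M$ and $u$ is a normal field on $\Sigma$. This splitting is not unique, so we impose a gauge condition.

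Let $\phi\ge0$ be a radial mollifier supported in the unit ball of $\mathbb R^N$. Let $\pi_x:\mathbb E\to T_xM$ be the orthogonal projection. Fix $\kappa>0$ with $\|1-\kappa\Theta\|<1$ on $M$, and define
$$\mathcal S(X,u)(x)=\pi_x\Big[\int_{T_xM}\phi(\xi)X(\exp_xh\xi)\,d\xi+\kappa\int_\Sigma h^{-N}\phi\big(\operatorname{dist}(x,\cdot)/h\big)\,u\,d\mathfrak m\Big].$$

**Proposition 8.1.** *For small $\tau$ and every normal field $f\in C^{0,1/2}$, there are unique $X\in C^3$, $u\in C^{2,1/2}$ and $Z\in\mathfrak k$ such that*
$$\mathcal L(X+u)=f+Z^\perp,\qquad X=\mathcal S(X,u),\qquad X\perp_{L^2}\mathfrak k. \tag{8.1}$$
*They satisfy $\|X+u\|_*\le\tau^{-c_0/4}\|f\|$.*

*Proof.* The system is a compact perturbation of $(u,X,Z)\mapsto(Lu,X,Z)$, so it has index zero. It suffices to prove an a priori estimate.

Put $\delta=c_0/10$ and $\alpha=1-2\delta$, so that $h^{1-\alpha}=\tau^\delta$. Let $c$ be the exponent in Lemma 6.1(b) for this $\delta$. Fix $0<\epsilon<\min\{c,\delta,1/200\}$. Finally fix $p$ so large that $(n\tau^{-k})^{1/p}\le\tau^{-\epsilon}$. For a solution of (8.1), put
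$$\mathsf N=\|X\|_{C^{1,\alpha}}+\|\tilde u\|_p+|Z|,\qquad\tilde u=h^{-1-\alpha}u.$$

*Step 0: consequences of $\mathsf N\le1$ and $\|f\|\le1$.* Given $x$, let $X_0$ be a field of bounded $C^4$ norm that agrees near $x$ with the first-order Taylor polynomial of $X$ in normal coordinates. Writing $X=\mathcal S(X-X_0,u)+\mathcal S(X_0,0)$, we get
$$|\nabla^2X|\lesssim h^{\alpha-1},\qquad|\nabla^3X|\lesssim h^{\alpha-2}. \tag{8.2}$$
By (5.6), $\mathcal LX=(\operatorname{tr}_T\nabla^2X)^\perp+O(w)$. Hence $\tau\|L\tilde u\|\lesssim1$ and
$$\tau L\tilde u=F+O(\tau^\delta w),\qquad F=-h^{1-\alpha}(\operatorname{tr}_T\nabla^2X)^\perp .$$
Interior estimates on intrinsic balls of radius comparable to $\tau$ give $|\tilde u|\lesssim(n\tau^{-k})^{1/p}+1\lesssim\tau^{-\epsilon}$.

So Lemma 6.1 applies to a fixed multiple of $\tau^\epsilon\tilde u$. Part (a) and (8.2) give
$$\|X\|_*+\|u\|_*\lesssim\tau^{-\epsilon-\delta}\lg^2. \tag{8.3}$$
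Part (b) shows that the sheet average $v$ of $\tilde u$ satisfies the bounds and the equation in Lemma 7.1, and that $\|\tilde u\|_p\lesssim\|v\|_p+o(1)$.

By (8.3) and homogeneity, it remains to prove that $\mathsf N\lesssim\lg\cdot\|f\|$. Suppose this fails. Then there is a sequence $\tau\to0$ of solutions with $\mathsf N=1$ and $\lg\cdot\|f\|\to0$.

*Step 1: the scale $h$.* Take any points $x_\tau\to x$, and let $X_0$ be as above at $x_\tau$. Along a subsequence, $h^{-1-\alpha}(X-X_0)(hy)$ converges in $C^2_{\rm loc}$ to a field $X_\infty$ with $|X_\infty|\lesssim|y|^{1+\alpha}$. Also $v$ converges weakly to some $v_\infty$, and $F_\infty=-\Delta_TX_\infty^\perp$.

Since $\mathcal BX_\infty^\perp=0$, Lemmas 7.1 and 7.2 give $v_\infty+X_\infty^\perp=Y^\perp$ with $Y$ affine.

By (5.4), the vector measures $\tilde u\,d\mathfrak m$ and $v\,d\omega$ have the same blow-up limit on $\mathbb R^N$. Also $\mathcal S(X_0,0)=X_0+O(h^2)$. The gauge condition therefore becomes
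$$X_\infty-Y=\phi*\big((1-\kappa\Theta)(X_\infty-Y)\big).$$
Iterating $j$ times bounds $|X_\infty-Y|(y)$ by $C\|1-\kappa\Theta\|^j(1+|y|+j)^{1+\alpha}$, which tends to zero. Hence $X_\infty=Y$ is affine and $v_\infty=0$.

Lemma 7.1 now gives $\|v\|_{p,x_\tau}\to0$. Since the $x_\tau$ were arbitrary,
$$\|\tilde u\|_p\to0,\qquad h^{1-\alpha}\sup|\nabla^2X|\to0. \tag{8.4}$$

*Step 2: all scales.* We show that $\mathcal AX-\Theta Z\to0$ in the negative Hölder space $C^{\alpha-1}=B^{\alpha-1}_{\infty,\infty}$. By the standard description of this norm, we must prove that
$$\rho^{1-\alpha-N}\Big|\int_M\langle\mathcal AX-\Theta Z,Y\rangle\Big|\to0 \tag{8.5}$$
uniformly over $\rho\le1$ and fields $Y$ supported in a $\rho$-ball with $|\nabla^jY|\le\rho^{-j}$ for $j\le2$. For $\rho\le h$ this follows from (8.4).

Let $\rho\ge h$, and test the first equation of (8.1) against $Y$ using (5.8). By Lemma 5.1, (5.4) and (8.3), the error term in (5.8) is $o(\rho^N)$. By (5.4) and (5.5),
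$$\int\langle f+Z^\perp,Y\rangle\,d\mathfrak m=\int_M\langle\Theta Z,Y\rangle+o(\rho^N).$$
By (5.5) and (8.2),
$$\int\mathfrak q(X,Y)\,d\mathfrak m=Q_\mu(X,Y)+O(h\rho^{N-1}).$$
For $u$, integrate by parts once more and use (8.4):
$$\Big|\int\mathfrak q(u,Y)\,d\mathfrak m\Big|\lesssim\int_{B_\rho}|u|\,(\rho^{-2}+w\rho^{-1})\,d\mathfrak m\lesssim o(h^{1+\alpha})\rho^{N-2}+\tau^{-\epsilon}h^{1+\alpha}\rho^{N-1}\lg .$$
After multiplication by $\rho^{1-\alpha-N}$, all these errors together are at most $o(1)+Ch^{1-\alpha}+C\tau^{-\epsilon}h\lg$. This proves (8.5).

The operator $\mathcal A$ is elliptic and self-adjoint with kernel $\mathfrak k$, and $\Theta>0$. By Schauder theory, $(X,Z)\mapsto\mathcal AX-\Theta Z$ is an isomorphism from $(C^{1,\alpha}\cap\mathfrak k^\perp)\times\mathfrak k$ onto $C^{\alpha-1}$. So $\|X\|_{C^{1,\alpha}}+|Z|\to0$. Together with (8.4), this contradicts $\mathsf N=1$. ∎

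## 9. Proofs of the main results

*Proof of Theorem 1.1.*

*Existence.* Let $\mathcal Rf=X+u$ be the solution operator of Proposition 8.1. By Lemma 5.1 and (5.7), the map $f\mapsto-H_0-\mathcal N(\mathcal Rf)$ is a contraction of a ball of radius $O(\tau^{c_0})$. Its fixed point gives $V=\mathcal Rf$ with
$$\|V\|_*\lesssim\tau^{3c_0/4},\qquad\mathcal H(V)=Z^\perp,\quad Z\in\mathfrak k.$$

The map $\exp V$ is an immersion, and its mean curvature vector is $Z^\perp+o(|Z|)$. Its first variation along the Killing field $Z$ vanishes. By (5.5), this gives $\int_M\langle\Theta Z,Z\rangle=o(|Z|^2)$. Hence $Z=0$ for small $\tau$.

So $\exp V$ is a $C^{2,1/2}$ minimal immersion. Locally it is a graph solving the minimal surface system, so it is smooth after reparametrization. Since $|V|+|\nabla V|\to0$, (5.5) shows that its varifold divided by $n$ converges to $\mu$.

*Connectedness.* Take any union of components of $\Sigma$. Let $\vartheta:\Omega\to\{0,1\}$ indicate the sheets that it contains. For a smooth vector field $Y$, put $v(a,z)=(\vartheta Y^\perp)(a_j,z)$ for $a\in P_j$.

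All the sheets at a site have the same value of $\vartheta$, and $B$ vanishes on translations. Hence $\mathcal Kv=O(\ell_0)$. Also $\tau\Delta v=O(\tau)$.

Blow up at any $x_\tau\to x$, choosing $Y$ with $Y(x)\ne0$. By Lemmas 7.1 and 7.2, a subsequence of $v$ converges weakly to $Y_1^\perp$, where $Y_1$ is constant because $v$ is bounded. Extend $Y_1$ to a smooth field and apply Lemma 7.1 to $v-Y_1^\perp$. This shows that the convergence is strong.

Thus at almost every $\omega\in\Omega_x$, either $Y_1^\perp=0$ or $(Y_1-Y(x))^\perp=0$. This forces $Y_1=0$ or $Y_1=Y(x)$. Consequently the average of $\vartheta$ over $\iota^{-1}(B_h(x))$ is close to $0$ or $1$, uniformly in $x$. This average is continuous in $x$, and $M$ is connected, so the same alternative holds everywhere.

Every union of components therefore carries a fraction $o(1)$ or $1-o(1)$ of the area. It follows that one component carries a fraction $1-o(1)$. Discard the others. Lemma 3.2 and a diagonal argument complete the proof. ∎

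*Proof of Corollary 1.2.*

(1) Apply the theorem to the Liouville measure on each component of $M$. This measure has full support, and the tangent planes of finitely many closed submanifolds form a closed null set.

(2) White [Whi] shows that every minimal immersion of a closed manifold factors through a covering onto a simple one, meaning one of multiplicity one almost everywhere. He also proves that, for a generic metric in any conformal class, every simple closed minimal immersion of dimension less than $N/2$ is an embedding. Passing to the simple immersion does not change the normalized varifold.

(3) Average the given varifold against smooth positive probability densities on $SO(N+1)$ that concentrate at the identity. This group acts transitively on $G$ by isometries of the sphere, so the averages are stationary and diffuse. Apply the theorem to them and take a diagonal sequence. ∎
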